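# Hidden symmetries and canonical Schwartz spaces for cones over flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a cone or multi-cone over a flag variety $G/P$, for example the light cone, any highest weight orbit, or any Braverman–Kazhdan space $G/[P,P]$. We prove that the algebra of algebraic differential operators on half-forms on $X$ does not change when $P$ is replaced by another parabolic subgroup with the same Levi factor. It is simple, Noetherian and finitely generated.

We deduce that this algebra is essentially self-adjoint on $L^2(X(F))$, for $F=\mathbb R$ or $\mathbb C$ and any $F$-form of $G$ for which the cone is defined. Thus $X$ has a canonical Schwartz space, and there is no freedom in the boundary conditions at the singularities. For the light cone this is the Schwartz space of the Bernstein–Subag model of the hydrogen atom.

For all complex groups, and for all parabolic subgroups of $SL_n(\mathbb R)$, we realize the isomorphisms by unitary Fourier transforms. In these cases the Schwartz space is the sum of the Fourier transforms of the ordinary Schwartz spaces of the open orbits.

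## 1 Introduction

### 1.1 Overview

Bernstein and Subag [BS] model the hydrogen atom on the light cone $C$ of a Lorentzian space of even dimension $n$. The states form the Hilbert space $\boldsymbol H=L^2(C_0(\mathbb R))$, where $C_0=C\setminus\{0\}$. The observables lie in the algebra $\mathcal D(C)$ of algebraic differential operators. The model rests on two facts.

* The algebra has a hidden symmetry. It contains second order operators that play a role dual to that of the linear functions.
* The algebra acts self-adjointly on a Schwartz space $\mathcal S(\boldsymbol H)$, which takes the place of boundary conditions at the vertex.

Both facts come from the group $O(n,2)$, and $\mathcal S(\boldsymbol H)$ is defined through its minimal representation. It is suggested in [BS] that such implicit boundary conditions should be useful in other settings. However, most singular varieties have no such group, and their differential operators can behave badly [BGG]. One would like to know whether the algebra alone determines the boundary conditions, and for which varieties.

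The same question arises in harmonic analysis. Braverman and Kazhdan [BK1, BK2] proposed to define archimedean Schwartz functions on certain singular varieties by the condition
$$Du\in L^2\quad\text{for every algebraic differential operator }D .$$
The resulting space is expected to carry a Fourier theory; see the introduction of [H2]. It is not even clear that one may integrate by parts in it. For the Weyl algebra acting on $\mathbb R\setminus\{0\}$, for instance, a boundary term survives.

The purpose of this paper is to establish both the hidden symmetry and the uniqueness of boundary conditions for cones over all flag varieties. We also show that the second property follows from the first.

We now describe earlier work. For the basic affine space $G/U$ the hidden symmetry is the Gelfand–Graev action; see [BBP, GK]. In that case the algebra is Noetherian by [BBP] and simple by [LS], and Fourier invariance of the Schwartz space is stated in [BK1]. For even-dimensional quadric cones see [KM, Sl].

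Hsu [H1, H2], building on [GHL], treats the algebra and the Schwartz space of $G/[P,P]$ when $P$ is maximal and $G$ is split and not of type $E$ or $F$. Our normalization differs from his in some cases (Section 4.3), and we do not use his results. For general parabolic subgroups of $SL_n$, Grantcharov and Slipper [GS] construct the quasi-classical isomorphisms and describe their quantization as expected. The cotangent bundles of our varieties are studied in [FL].

We borrow two ideas. The partition of unity of Section 2.2.2 follows [BBP]. The use of finite-dimensional representations to shift the parameter of an intertwining integral follows Vogan and Wallach [VW]. The main new steps are the normalization by Gauss's lemma in Section 3.2 and the vanishing of the boundary form in Section 4.2. Neither involves a case-by-case computation.

### 1.2 Structure of the paper and main results

#### 1.2.1 The cones

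Let $G$ be a connected complex semisimple group, $M$ a Levi subgroup, and $\Lambda$ a subgroup of the character group $X^*(M)$. Let $T$ be the torus with character group $\Lambda$, and let $M_\Lambda$ be the kernel of $M\to T$.

Let $\mathcal P$ be the set of parabolic subgroups $P=MU_P$ for which $\Lambda$ contains a strictly $P$-dominant character. We assume that $\mathcal P$ is nonempty. For $P\in\mathcal P$ put
$$X_P=G/M_\Lambda U_P .$$
This is a quasi-affine variety and a $T$-torsor over $G/P$. Its affine closure is usually singular. If $\Lambda$ has rank one, $X_P$ is the orbit of a highest weight vector. If $\Lambda=X^*(M)$, then $X_P=G/[P,P]$.

We write $\mathcal O_P=\mathbb C[X_P]$. We write $\mathcal D_P$ for the algebra of global algebraic differential operators on half-forms on $X_P$. The Lie algebra $\mathfrak g\oplus\mathfrak t$ maps to it by Lie derivatives. When $X_P$ has an invariant volume form, as for $G/[P,P]$ and for quadric cones, $\mathcal D_P$ is the usual algebra of differential operators. Section 2 develops its basic properties.

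#### 1.2.2 The hidden symmetry

The varieties $X_P$, $P\in\mathcal P$, need not be isomorphic [GS]. In Section 3 we prove the following.

**Theorem A.**

1. *For $P,Q\in\mathcal P$ there is an algebra isomorphism $\Phi_{QP}:\mathcal D_P\to\mathcal D_Q$ that is the identity on $\mathfrak g\oplus\mathfrak t$. It is unique up to the action of $T$.*
2. *The algebra $\mathcal D_P$ is simple, Noetherian and finitely generated. It is generated by $\mathfrak g\oplus\mathfrak t$ and the commutative subalgebras $\Phi_{PQ}(\mathcal O_Q)$.*
3. *A $\mathcal D_P$-module whose localizations to all the varieties $X_Q$ vanish is zero.*

#### 1.2.3 The canonical Schwartz space

Let $F=\mathbb R$ or $\mathbb C$. Assume that $G$, $M$, $P$ and all characters in $\Lambda$ are defined over $F$. The group $G$ need not be split. Let $\boldsymbol H_P$ be the Hilbert space of square integrable half-densities on $X_P(F)$.

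Put $\mathcal A_P=\mathcal D_P$ if $F=\mathbb R$, and $\mathcal A_P=\mathcal D_P\otimes\overline{\mathcal D_P}$ if $F=\mathbb C$. This algebra acts on smooth half-densities, and the formal adjoint makes it a $*$-algebra. Define the Fréchet space
$$\mathcal S_P=\{u\text{ smooth}\mid Du\in\boldsymbol H_P\text{ for all }D\in\mathcal A_P\}.$$
Section 4 proves the following, with self-adjointness understood as in [Po] and [BS, §5.1].

**Theorem B.** *For all $u,v\in\mathcal S_P$ and $D\in\mathcal A_P$,*
$$\langle Du,v\rangle=\langle u,D^*v\rangle .$$
*The action of $\mathcal A_P$ on compactly supported smooth half-densities is essentially self-adjoint. Its only self-adjoint extension is the action on $\mathcal S_P$.*

In particular, the Schwartz space of [BS] is determined by $\mathcal D(C)$ alone.

#### 1.2.4 The Fourier transforms

Let $\mathcal S_P^\circ\subset\mathcal S_P$ be the ordinary Schwartz space of the manifold $X_P(F)$. Its elements decrease rapidly, with all derivatives, at infinity and at the boundary. Section 5 and the appendix prove the following.

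**Theorem C.** *Assume one of the following:*

* *$F=\mathbb C$;*
* *$F=\mathbb R$, $G$ is split and simply connected, $\Lambda=X^*(M)$, and either $G=SL_n$ or $M$ is a torus.*

*Then there are unitary $G(F)\times T(F)$-equivariant operators $\mathcal F_{QP}:\boldsymbol H_P\to\boldsymbol H_Q$ with $\mathcal F_{QP}(\mathcal S_P)=\mathcal S_Q$. For a suitable choice of $\Phi_{QP}$ they satisfy $\mathcal F_{QP}D=\Phi_{QP}(D)\mathcal F_{QP}$. Moreover,*
$$\mathcal S_P=\sum_{Q\in\mathcal P}\mathcal F_{PQ}(\mathcal S_Q^\circ).$$

#### 1.2.5 Concluding remarks

Theorem C identifies the definition of the Schwartz space by differential operators with the archimedean analogue of the $p$-adic definition in [BK1, BK2].

We do not determine all real forms for which Theorem C holds. Some restriction is to be expected. For $p,q\ge3$ and $p+q$ odd, no cover of $SO_0(p+1,q+1)$ has a minimal representation [V]. Theorem B nevertheless applies to the null cone of signature $(p,q)$.

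## 2 The algebra of differential operators on a cone

In this section we view elements of $\mathcal D_P$ as polynomial families of operators on $G/P$. We then construct operators of negative degree.

### 2.1 Differential operators

#### 2.1.1 Functions and localization

Let $\mathcal C_P\subset\Lambda_{\mathbb R}$ be the closed cone of $P$-dominant elements, and put $\Lambda_P=\Lambda\cap\mathcal C_P$. The cones $\mathcal C_P$, $P\in\mathcal P$, have nonempty interior and cover $\Lambda_{\mathbb R}$.

For $\mu\in\Lambda$, let $V_\mu$ be the irreducible $G$-module with extremal weight $\mu$. Let $v_\mu$ be a vector of that weight. The group $M$ acts on it through $\mu$. By the Borel–Weil theorem,
$$\mathcal O_P=\bigoplus_{\mu\in\Lambda_P}\mathcal O_{P,\mu},\qquad \mathcal O_{P,\mu}\mathcal O_{P,\mu'}=\mathcal O_{P,\mu+\mu'} .$$
Here $\mathcal O_{P,\mu}$ is the irreducible $G$-module spanned by the coordinates of $gv_\mu$. These functions have no common zero on $X_P$.

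Fix a strictly dominant $\nu_P\in\Lambda_P$ and put $\mathcal O_P^m=\mathcal O_{P,m\nu_P}$. For $0\ne z\in\mathcal O^1_P$ the open set $\{z\neq0\}$ is affine. Since $G$ acts transitively, its algebra of operators is the Ore localization
$$\mathcal D_P[z^{-1}]=\mathcal O_P[z^{-1}]\,\mathcal U(\mathfrak g).$$
Every monomial of high degree in a basis of $\mathcal O_P^1$ is divisible by a high power of one basis element. Hence, for each $D\in\mathcal D_P$,
$$\mathcal O_P^mD\subset\mathcal O_P\,\mathcal U(\mathfrak g)\qquad\text{for all large }m. \tag{1}$$

#### 2.1.2 The grading and the content

The action of $T$ gives a grading $\mathcal D_P=\bigoplus_{\mu\in\Lambda}\mathcal D_{P,\mu}$. Put $Z=S(\mathfrak t)=\mathbb C[\Lambda_{\mathbb C}]$, and let $K$ be its fraction field. For $p\in Z$ and $D$ of degree $\mu$ we have $pD=Dp(\lambda+\mu)$. Thus $\mathcal D_P^{\rm rat}=\mathcal D_P\otimes_ZK$ is a graded algebra.

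Let $\mathcal L_P(\lambda)$ denote the local half-forms on which $\mathfrak t$ acts by $\lambda\in\Lambda_{\mathbb C}$. They correspond to local functions on $G$ on which $\mathfrak p$ acts from the right by $\lambda-\rho_P$, where $\rho_P$ is the half-sum of the roots of $U_P$. An element of $\mathcal D_{P,\mu}$ is the same as a polynomial family of differential operators
$$D(\lambda):\mathcal L_P(\lambda)\to\mathcal L_P(\lambda+\mu)$$
on $G/P$. Over a trivializing affine open set $W\subset G/P$ it is an element of $\mathcal D(W)\otimes Z$.

Transposition $D\mapsto D^t$ is an anti-involution of $\mathcal D_P$. It fixes $\mathcal O_P$ and satisfies $D^t(\lambda)=D(-\lambda-\mu)^t$.

Fix a monomial order on $Z$, so that monic rational functions are defined. Translations of $\lambda$ preserve them. Let $0\neq D\in\mathcal D^{\rm rat}_{P,\mu}$. Its *content* $\operatorname{ct}(D)\in K^\times$ is the monic greatest common divisor of its coefficients with respect to a $\mathbb C$-basis of $\mathcal D(W)$. Restriction to smaller open sets is injective, so the content does not depend on $W$.

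The ring $\mathcal D(W)\otimes Z/(p)$ is a domain for every irreducible $p$. Gauss's lemma therefore gives
$$\operatorname{ct}(D'D)(\lambda)=\operatorname{ct}(D')(\lambda+\mu)\operatorname{ct}(D)(\lambda),\qquad D\in\mathcal D_P\iff\operatorname{ct}(D)\in Z. \tag{2}$$

#### 2.1.3 Operators of degree zero

**Lemma.** *The algebra $\mathcal D_{P,0}$ is a finitely generated left $\mathcal U(\mathfrak g)$-module.*

*Proof.* Its principal symbols are functions on $T^*X_P/T=G\times^P(\mathfrak m_\Lambda+\mathfrak u_P)^\perp$. This variety is closed in $G/P\times\mathfrak g^*$, hence proper over $\mathfrak g^*$. So $\operatorname{gr}\mathcal D_{P,0}$ is a submodule of a finitely generated $S(\mathfrak g)$-module. ∎

### 2.2 Fine structure of the algebra

#### 2.2.1 Translation operators

Fix a Borel subgroup of $M$, with half-sum of positive roots $\rho_M$. Let $(\,,)$ be the form on weights given by the Killing form.

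Let $\mu\in\Lambda$. Write the highest weights of the irreducible $M$-constituents of $V_\mu$ other than $\mathbb Cv_\mu$ as $\mu+\beta$, with repetitions. Put
$$\ell_\beta(\lambda)=(\beta,\beta)+2(\beta,\rho_M)-2(\beta,\lambda).$$
Each $\beta$ is nonzero and $M$-dominant, so $\ell_\beta(0)>0$.

**Proposition.** *For $Q\in\mathcal P$ there are $G$-equivariant rational families of differential operators*
$$\iota^Q:\mathcal L_Q(\lambda)\to V_\mu\otimes\mathcal L_Q(\lambda+\mu),\qquad \pi^Q:V_\mu\otimes\mathcal L_Q(\lambda+\mu)\to\mathcal L_Q(\lambda)$$
*with the following properties.*

1. *We have $\pi^Q\iota^Q=1$. The operator $\Pi=\iota^Q\pi^Q$ is a polynomial in the Casimir operator, with coefficients in $K$ that do not depend on $Q$.*
2. *The $v_\mu$-coefficient of $g^{-1}(\iota^Qf)(g)$ is $f(g)$. If $\mu\in\Lambda_Q$, then $(\iota^Qf)(g)=f(g)\,gv_\mu$.*
3. *The product of the $\ell_\beta$ is a denominator for $\pi^Q$. For $\iota^Q$ it suffices to use those $\beta$ that are sums of roots of $U_Q$.*
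4. *Every equivariant rational family with the same source and target as $\iota^Q$ is a $K$-multiple of it.*

*Proof.* The substitution $s(g)\mapsto g^{-1}s(g)$ identifies $V_\mu\otimes\mathcal L_Q(\lambda+\mu)$ with the sections of the twisted homogeneous bundle with fiber $V_\mu\otimes\mathbb C_{\rho_Q-\lambda-\mu}$. A composition series of the $Q$-module $V_\mu$ filters this bundle.

The Casimir operator $\Omega$ preserves the filtration. On the piece indexed by $\beta$ the infinitesimal character is that of $\lambda-\beta-\rho_M$. Let $\Omega_0(\lambda)$ be the eigenvalue of $\Omega$ on the piece $\mathbb Cv_\mu$, which is $\mathcal L_Q(\lambda)$. On the piece $\beta$ the eigenvalue is then $\Omega_0(\lambda)+\ell_\beta(\lambda)$. Consequently
$$\Pi=\prod_\beta\Big(1-\frac{\Omega-\Omega_0(\lambda)}{\ell_\beta(\lambda)}\Big)$$
is the projection onto the $\Omega_0(\lambda)$-eigenspace.

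The $Q$-submodule $V'=\mathcal U(\mathfrak u_Q)v_\mu$ has $\mathbb Cv_\mu$ as a quotient. The eigenspace lies in the subbundle defined by $V'$ and maps isomorphically onto this quotient. Define $\pi^Q$ as $\Pi$ followed by the quotient map. Define $\iota^Qf$ by applying $\Pi$ to any local lift of $f$ to the subbundle. On the subbundle, only the factors of $\Pi$ that belong to $V'$ are needed. This proves assertions 1–3.

An equivariant family $j$ commutes with $\Omega$, so $j=\iota^Q\pi^Qj$. The operator $(\pi^Qj)(\lambda)$ is an invariant differential operator on $\mathcal L_Q(\lambda)$. It is a scalar, because $S^k(\mathfrak g/\mathfrak q)$ has no $M$-invariants for $k>0$. ∎

A basis of $V_\mu$ gives components $\iota_i^Q\in\mathcal D^{\rm rat}_{Q,\mu}$ and $\pi_i^Q\in\mathcal D^{\rm rat}_{Q,-\mu}$ with $\sum_i\pi^Q_i\iota^Q_i=1$. In particular, every $\mathcal D_{Q,\mu}$ contains an element of content $1$.

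#### 2.2.2 A partition of unity

Call a polynomial *$Q$-positive* if it is a nonzero constant times a product of factors $a+\zeta(\lambda)$. Here $a>0$, and $\zeta$ is a nonzero real linear form that is nonnegative on $\mathcal C_Q$. Such a polynomial has no zero with $\operatorname{Re}\lambda\in\mathcal C_Q$.

If $\mu\in\Lambda_Q$, then $(\beta,\cdot)\le0$ on $\mathcal C_Q$. So the product $\prod\ell_\beta$ is $Q$-positive. Let $b_Q$ be this product for $\mu=\nu_Q$. Then
$$b_Q=\sum_iy_ix_i,\qquad x_i=\iota^Q_i\in\mathcal O^1_Q,\quad y_i=b_Q\pi^Q_i\in\mathcal D_{Q,-\nu_Q}.$$
Put
$$b_{Q,m}(\lambda)=\prod_{j=0}^{m-1}b_Q(\lambda+j\nu_Q),\qquad \check b_{Q,m}(\lambda)=b_{Q,m}(-\lambda).$$
The polynomial $b_{Q,m}$ is $Q$-positive and equals $\sum y_{i_1}\cdots y_{i_m}x_{i_m}\cdots x_{i_1}$. This identity and its transpose give
$$b_{Q,m}\in\mathcal D_{Q,-m\nu_Q}\,\mathcal O_Q^m,\qquad \check b_{Q,m}\in\mathcal O_Q^m\,\mathcal D_{Q,-m\nu_Q}. \tag{3}$$
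The cones $\mathcal C_Q$ cover $\Lambda_{\mathbb R}$, so the polynomials $b_{Q,m}$, $Q\in\mathcal P$, have no common zero. By the Nullstellensatz,
$$\sum_{Q}Z\,b_{Q,m}=Z=\sum_QZ\,\check b_{Q,m}. \tag{4}$$

## 3 The hidden symmetry

In this section we prove Theorem A. We first obtain an isomorphism with rational coefficients, and then remove its zeros and poles.

### 3.1 The rational isomorphism

#### 3.1.1 Intertwining integrals

Take the split form of $G$ and $M$ over $F$. Either choice of $F$ will do for Theorem A.

For a character $\chi:T(F)\to\mathbb C^\times$, let $I_P(\chi)$ be the space of smooth half-densities on $X_P(F)$ that transform by $\chi$. Equivalently, these are the smooth functions on $G(F)$ with
$$f(gmu)=\chi(m)\delta_P(m)^{-1/2}f(g),$$
where $\delta_P$ is the modulus character. Put $\mathfrak a=\operatorname{Hom}(\Lambda,\mathbb R)$, and define $\operatorname{Re}\chi\in\Lambda_{\mathbb R}$ by $|\chi(e^h)|=e^{\operatorname{Re}\chi(h)}$ for $h\in\mathfrak a$.

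An element of $\mathcal D^{\rm rat}_{P,\mu}$ gives a meromorphic family of operators $I_P(\chi)\to I_P(\chi\mu)$. This family determines the element.

Let $\bar P$ be the parabolic subgroup opposite to $P$. We use the following standard facts [KS, VW] about
$$R_{QP}(\chi)f(g)=\int_{(U_Q\cap U_{\bar P})(F)}f(gu)\,du .$$

* The integral converges absolutely when $\operatorname{Re}\chi$ is deep in $\mathcal C_Q$. It continues to a meromorphic family of $G(F)$-maps $I_P(\chi)\to I_Q(\chi)$.
* The product $R_{PQ}(\chi)R_{QP}(\chi)$ is a meromorphic scalar $\eta(\chi)$, generically nonzero on every component.
* With compatible Haar measures, $R_{QP}(\bar\chi^{-1})^*=R_{PQ}(\chi)$.

The poles of $R_{QP}$ and the zeros of $\eta$ lie on translates of root hyperplanes for roots outside $M$. Since $\Lambda$ contains a strictly dominant character, the facts remain valid on our family of characters.

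#### 3.1.2 Conjugation by the integral

**Proposition.** *Conjugation by $R=R_{QP}$ is a graded isomorphism $\Theta:\mathcal D_P^{\rm rat}\to\mathcal D_Q^{\rm rat}$ that is the identity on $\mathfrak g$ and $K$. For $\mu\in\Lambda_P$ it sends $\iota_i^P$ to $\iota_i^Q$.*

*Proof.* Let $\mu\in\Lambda_P$, and let $f\in I_P(\chi)$ with $\chi$ generic and $\operatorname{Re}\chi$ deep in $\mathcal C_Q$. The section $s=(1\otimes R)\iota^Pf$ is
$$s(g)=\int f(gu)\,guv_\mu\,du .$$
The operator $1\otimes R$ commutes with $\Pi$, so $s=\iota^Qf'$ for some $f'$. The $v_\mu$-coefficient of $uv_\mu$ is $1$. Assertion 2 of Proposition 2.2.1 therefore gives $f'=Rf$. Thus $(1\otimes R)\iota^P=\iota^QR$. It follows that
$$R\pi^P=\pi^Q(1\otimes R)\Pi=\pi^Q(1\otimes R).$$
Both identities continue meromorphically.

By (1) and the identity $D=\sum_i\pi_i^P\iota_i^PD$, the algebra $\mathcal D_P^{\rm rat}$ is generated by $K$, $\mathfrak g$, and the elements $\iota_i^P,\pi_i^P$ for $\mu\in\Lambda_P$. Hence conjugation by $R$ maps it into $\mathcal D_Q^{\rm rat}$.

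The same holds with $P$ and $Q$ exchanged. Either composite multiplies the component of degree $\mu$ by $\eta(\chi\mu)/\eta(\chi)$. This function must therefore lie in $K^\times$, and both composites are bijective. ∎

### 3.2 The isomorphism

#### 3.2.1 Existence

**Lemma.** *The isomorphism $\Theta$ preserves the content of elements of degree zero.*

*Proof.* By Lemma 2.1.3 there is a nonzero $q\in Z$ with $q\,\Theta(\mathcal D_{P,0})\subset\mathcal D_{Q,0}$. Apply this to the powers of a nonzero $D\in\mathcal D_{P,0}$. By (2),
$$q\cdot\operatorname{ct}(\Theta D)^n\in Z\qquad\text{for all }n\ge1 .$$
Hence $\operatorname{ct}(\Theta D)\in Z$, that is, $\Theta D\in\mathcal D_{Q,0}$. The same argument applies to $\Theta^{-1}$. So $\Theta$ restricts to a $Z$-linear bijection $\mathcal D_{P,0}\to\mathcal D_{Q,0}$, and such a map preserves content. ∎

For $0\ne D\in\mathcal D^{\rm rat}_{P,\mu}$ put
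$$c_\mu=\operatorname{ct}(D)/\operatorname{ct}(\Theta D).$$
This does not depend on $D$. To see it, multiply $D$ on the left by a fixed nonzero element of degree $-\mu$, and use (2) and the lemma. Formula (2) also gives
$$c_{\mu+\mu'}(\lambda)=c_{\mu'}(\lambda+\mu)\,c_\mu(\lambda). \tag{5}$$
Define
$$\boxed{\Phi_{QP}(D)=\Theta(D)\,c_\mu\qquad\text{for }D\text{ of degree }\mu.}$$
By (5) this is an isomorphism $\mathcal D^{\rm rat}_P\to\mathcal D^{\rm rat}_Q$. It preserves content, so it maps $\mathcal D_P$ onto $\mathcal D_Q$. It is the identity on $\mathfrak g\oplus\mathfrak t$.

#### 3.2.2 Uniqueness

An automorphism of $\mathcal D_P$ that fixes $\mathfrak g\oplus\mathfrak t$ is graded and $G$-equivariant. It is $Z$-linear, so it preserves content. By assertion 4 of Proposition 2.2.1, it multiplies each $\mathcal O_{P,\mu}$ by an element of $K$, and this element must be a constant.

These constants are multiplicative in $\mu$, so they come from an element of $T$. After removing that element, the automorphism fixes $\mathcal O_P\,\mathcal U(\mathfrak g)$. Since $\mathcal D_P$ is a domain, (1) shows that it is the identity. This proves the first assertion of Theorem A.

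**Remark.** An element $w\in G$ that normalizes $M$ and $\Lambda$ identifies $X_P$ with $X_{wPw^{-1}}$. It therefore gives an automorphism of $\mathcal D_P$, well defined up to $T$. For $G/U$ these are the Gelfand–Graev automorphisms.

#### 3.2.3 Ring-theoretic consequences

We prove the remaining assertions of Theorem A. Identify each $\mathcal D_Q$ with $\mathcal D=\mathcal D_P$.

*Localization.* Suppose that all localizations of a module vanish. Each of its elements is killed by all the spaces $\mathcal O_Q^m$ for some $m$. By (3) and (4) it is zero.

*The Noetherian property.* Let $z$ run over bases of the spaces $\mathcal O_Q^1$. The finitely many rings $\mathcal D[z^{-1}]$ are Noetherian, and localization is exact. An ascending chain of left ideals becomes stationary in each of them. By the previous paragraph it is stationary. Transposition handles right ideals.

*Simplicity.* Taking commutators with functions shows that a nonzero two-sided ideal meets each $\mathcal O_Q$ nontrivially. The intersection is an ideal stable under $\mathfrak g\oplus\mathfrak t$. So it contains some $\mathcal O_{Q,\mu}$, and hence $\mathcal O_Q^m$ for large $m$. By (3) and (4) the two-sided ideal contains $1$.

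*Generators.* Let $\mathcal D'$ be generated by $\mathfrak g\oplus\mathfrak t$ and the finitely generated algebras $\mathcal O_Q$. Apply assertion 4 of Proposition 2.2.1 on $X_{\bar Q}$ to the operators $y_i$ of Section 2.2.2. Together with (2), it gives $y_i\in\mathcal O_{\bar Q}Z\subset\mathcal D'$. For $D\in\mathcal D$, formula (1) now gives $b_{Q,m}D\in\mathcal D'$ for all $Q$ and large $m$. By (4), $D\in\mathcal D'$. ∎

## 4 The canonical self-adjoint action

In this section we prove Theorem B. We work in the setting of Section 1.2.3 and drop the index $P$ from $X,\mathcal D,\mathcal A,\boldsymbol H,\mathcal S$.

### 4.1 The maximal domain

#### 4.1.1 The adjoint action

The adjoint of the action on compactly supported smooth half-densities has the following domain: all $u\in\boldsymbol H$ such that every distributional derivative $Du$, $D\in\mathcal A$, lies in $\boldsymbol H$. The vector fields of $\operatorname{Lie}G(F)$ span every tangent space, so such $u$ are smooth. Thus the adjoint domain is $\mathcal S$.

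Every symmetric extension is contained in the adjoint action. If the adjoint action is symmetric, it is therefore self-adjoint, and it is the only self-adjoint extension. So Theorem B reduces to the vanishing of the *boundary form*
$$B(D;u,v)=\langle Du,v\rangle-\langle u,D^*v\rangle,\qquad u,v\in\mathcal S .$$

#### 4.1.2 Polar coordinates

Write $T(F)=T_c\times\exp\mathfrak a$ with $T_c$ compact. Since $T$ is split, $X(F)$ is a principal $T(F)$-bundle over the compact manifold $(G/P)(F)$. Hence
$$X(F)\cong\Sigma\times\mathfrak a$$
with $\Sigma$ compact. We write $h$ for the coordinate in $\mathfrak a$. The group $T(F)$ acts unitarily on $\boldsymbol H$ and smoothly on $\mathcal S$.

For $F=\mathbb C$, the *total degree* of an element of $\mathcal D_\mu\otimes\overline{\mathcal D_{\mu'}}$ is $\mu+\mu'$. For $F=\mathbb R$ the total degree is the degree. An operator of total degree $\mu$ has the form $e^{\mu(h)}E$, where $E$ is a smooth differential operator invariant under $\exp\mathfrak a$.

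Every such $E$ is a combination of products of elements of $\operatorname{Lie}G(F)$, with coefficients in $C^\infty(\Sigma)$. For $\mu\in\Lambda_P$ and a basis $x_i$ of $\mathcal O_{P,\mu}$, we also have $e^{\mu(h)}\le C\sum|x_i|$. Therefore
$$e^{\mu(h)}Eu\in\boldsymbol H\qquad(u\in\mathcal S,\ \mu\in\Lambda_P), \tag{6}$$
with continuous dependence on $u$. In these coordinates, $\mathcal S_P^\circ$ consists of the smooth $u$ that satisfy (6) for all $\mu\in\Lambda$ and all invariant $E$.

### 4.2 Vanishing of the boundary form

#### 4.2.1 Operators of dominant degree

Let $J$ be the space of $D\in\mathcal A$ with $B(D;\cdot,\cdot)=0$. It is stable under $*$. It is a subalgebra, because
$$B(D_1D_2;u,v)=B(D_1;D_2u,v)+B(D_2;u,D_1^*v). \tag{7}$$

**Lemma.**

1. *Every operator whose total degree lies in $\Lambda_P$ belongs to $J$.*
2. *Let $D,x,y$ have total degrees $\mu,\nu,-\nu$, with $\nu$ and $\mu+\nu$ in $\Lambda_P$. Then $Dxy$ and $yxD$ belong to $J$.*

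*Proof.* Choose $\psi\in C_c^\infty(\mathfrak a)$ equal to $1$ near $0$, and put $u_n=\psi(h/n)u$. If $D$ has total degree in $\Lambda_P$, then (6) and the Leibniz rule give $u_n\to u$ and $Du_n\to Du$ in $\boldsymbol H$. Since $u_n$ has compact support, $B(D;u_n,v)=0$. This proves the first assertion.

In the second assertion, $xy$, $x$ and $Dx$ lie in $J$. By (7),
$$B(Dxy;u,v)=B(D;xyu,v)=B(Dx;yu,v)=0 .$$
Taking adjoints gives the statement about $yxD$. ∎

#### 4.2.2 An algebraic lemma

The next lemma is where the hidden symmetry enters.

**Lemma.** *Let $D,D_1\in\mathcal D_\mu$ with $\operatorname{ct}(D_1)=1$. Let $\ell\in Z$ have degree one and vanish at a point of the segment $[0,-\mu]\subset\Lambda_{\mathbb R}$. Then there is $p\in Z$, not divisible by $\ell$, such that*
$$Dp\in\mathcal D_0\,D_1\,\mathcal D_0 .$$

*Proof.* Choose $Q$ with $\mu\in\mathcal C_Q$. Since $\Phi_{QP}$ preserves degree and content, we may compute on $X_Q$.

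Choose a basis $z_i$ of $\mathcal O_Q^1$ consisting of translates of an extremal vector. Each $W_i=\{z_i\ne0\}\subset G/Q$ is then a translate of the big cell. Put
$$\mathcal R_i=\mathcal D[z_i^{-1}]_0,\qquad \mathcal R_{ij}=\mathcal D[(z_iz_j)^{-1}]_0\cong\mathcal D(W_i\cap W_j)\otimes Z .$$

We claim that $\mathcal N=\mathcal R_iD_1\mathcal R_j$ is an $\mathcal R_{ij}$-bimodule. Let $f=z_j/z_i$, so that $f\in\mathcal R_i$ and $f^{-1}\in\mathcal R_j$. The map $d\mapsto fdf^{-1}$ preserves $\mathcal N$. It differs from the identity by a map that lowers the order, so its inverse also preserves $\mathcal N$. For $d\in\mathcal N$ we get
$$f^{-1}d=(f^{-1}df)f^{-1}\in\mathcal N,\qquad df=f(f^{-1}df)\in\mathcal N .$$
The ring $\mathcal R_{ij}$ is generated by $\mathcal R_i$ and $f^{-1}$, and also by $\mathcal R_j$ and $f$. This proves the claim.

Let $t^\mu$ be an invertible function of degree $\mu$ over $W_i$. Then $t^{-\mu}\mathcal N$ is a two-sided ideal of $\mathcal R_{ij}$. The algebra $\mathcal D(W_i\cap W_j)$ is simple with center $\mathbb C$. So this ideal is generated by an ideal $\mathfrak b_{ij}\subset Z$. Since $\operatorname{ct}(D_1)=1$, the ideal $\mathfrak b_{ij}$ is not contained in $(\ell)$.

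Choose $q\in\bigcap_{i,j}\mathfrak b_{ij}$ outside the prime ideal $(\ell)$. Then $Dq\in\mathcal R_iD_1\mathcal R_j$ for all $i,j$. Clearing denominators on both sides, as in the proof of (1), gives
$$\mathcal O_Q^m\,Dq\,\mathcal O_Q^m\subset\mathcal D_{m\nu_Q}\,D_1\,\mathcal D_{m\nu_Q}$$
for large $m$. By (3), $b_{Q,m}\,Dq\,\check b_{Q,m}\in\mathcal D_0D_1\mathcal D_0$. This element equals $Dp$, where
$$p(\lambda)=b_{Q,m}(\lambda+\mu)\,q(\lambda)\,b_{Q,m}(-\lambda).$$
For $\lambda\in[0,-\mu]$, both $\lambda+\mu$ and $-\lambda$ lie in $\mathcal C_Q$. So the two outer factors have no zero on the segment, and $\ell$ does not divide $p$. ∎

#### 4.2.3 An analytic lemma

Fix $D\in\mathcal A$ of total degree $\mu$, and fix $v\in\mathcal S$. For $u\in\mathcal S$ define a smooth function on $\mathfrak a$ by
$$\phi_u(h)=B(D;e^hu,v)=e^{-\mu(h)}\langle e^hDu,v\rangle-\langle e^hu,D^*v\rangle. \tag{8}$$
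An element $p\in S(\mathfrak a_{\mathbb C})$ is a polynomial on $\Lambda_{\mathbb C}$. It acts on $\mathcal S$, and it acts on functions on $\mathfrak a$ as a constant coefficient operator $p(\partial)$. We have $p(\partial)\phi_u=\phi_{pu}$.

**Lemma.** *Let $\ell=\xi-c$ with $0\neq\xi\in\mathfrak a$ and $c\in\mathbb R$. Suppose that $\phi_u\ne0$ and $\ell(\partial)\phi_u=0$. Then $\ell$ vanishes at a point of $[0,-\mu]$, and $\ell$ divides every polynomial that annihilates $\phi_u$.*

*Proof.* Since $\boldsymbol H\cong L^2(\Sigma)\otimes L^2(\mathfrak a)$, both matrix coefficients in (8) are Fourier transforms of integrable functions. In particular they tend to zero at infinity. Hence
$$e^{ct}\phi_u(h)=\phi_u(h+t\xi)=o\big(e^{-t\mu(\xi)}\big)+o(1)\qquad(t\to\pm\infty).$$
So $c$ lies strictly between $0$ and $-\mu(\xi)$. This proves the first assertion. It also shows that $\mathfrak a=\mathbb R\xi\oplus\ker\mu$.

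The restriction of $\phi_u$ to $\ker\mu$ is therefore nonzero. By (8) it is the Fourier transform of an integrable function, so no nonzero constant coefficient operator on $\ker\mu$ annihilates it. Every polynomial is congruent modulo $\ell$ to such an operator or to zero. The second assertion follows. ∎

#### 4.2.4 Proof of Theorem B

Since $J$ is a $*$-subalgebra, it suffices to show that every $D\in\mathcal D_\mu$ lies in $J$. Suppose that $B(D;u,v)\ne0$. Choose $m$ with $\mu+m\nu_P\in\Lambda_P$, and write $b=b_{P,m}$.

**The case $F=\mathbb R$.** If $p\in Z$ and $Dp\in J$, then (7) shows that $p(\partial)\phi_w=0$ for every $w\in\mathcal S$. By (3) and Lemma 4.2.1 we have $D\check b\in J$. So $\phi_u$ is annihilated by a product of real linear factors.

Apply these factors to $u$ one at a time. We may then assume that $\phi_u\ne0$ and $\ell(\partial)\phi_u=0$ for one factor $\ell$. By Lemma 4.2.3, $\ell$ vanishes at a point of $[0,-\mu]$.

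Choose $D'\in\mathcal D_\mu$, $x\in\mathcal O_P^m$ and $y\in\mathcal D_{-m\nu_P}$, all of content $1$. The product $D_1=D'xy$ has content $1$ by (2). It lies in $J$ by Lemma 4.2.1. Lemma 4.2.2 now gives $p$, not divisible by $\ell$, with
$$Dp\in\mathcal D_0D_1\mathcal D_0\subset J .$$
Then $p(\partial)\phi_u=0$, contrary to Lemma 4.2.3.

**The case $F=\mathbb C$.** Write $\lambda'$ for the variable of the antiholomorphic copy of $Z$. Polynomials in $\lambda'$ commute with $D$. The complex conjugate of (3) and Lemma 4.2.1 show that $D\,b(-\lambda')$ and $b(\lambda')D=D\,b(\lambda')$ both lie in $J$.

By continuity we may assume that $u$ transforms under $T_c$ by a character $\kappa\in\Lambda$. On such vectors $\lambda'$ acts as $(\sigma-\kappa)/2$, where $\sigma$ is the variable of $S(\mathfrak a_{\mathbb C})$. Thus $b(\lambda')$ and $b(-\lambda')$ are products of real linear factors in $\sigma$, and both annihilate $\phi_u$.

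As in the real case, we may assume that one linear factor annihilates $\phi_u\neq0$. By Lemma 4.2.3 it divides both polynomials. But $b$ is $P$-positive, so $b$ and $\check b$ have no common factor. ∎

### 4.3 The hydrogen atom

Let $(\mathcal V,q)$ be an indefinite nondegenerate real quadratic space of dimension $n\ge3$. Let $G=SO(q)$, let $P$ be the stabilizer of a real isotropic line, and let $\Lambda$ be generated by the character of that line. Then $X_P$ is the regular null cone $C_0$. Its invariant volume form identifies $\mathcal D_P$ with $\mathcal D(C)$, and $\boldsymbol H_P$ with $L^2(C_0(\mathbb R))$.

**Corollary.** *The action of $\mathcal D(C)$ on $C_c^\infty(C_0(\mathbb R))$ has exactly one self-adjoint extension. In the even-dimensional Lorentzian case, the Schwartz space of* [BS] *is*
$$\mathcal S(\boldsymbol H)=\{u\in C^\infty(C_0(\mathbb R))\mid \mathcal D(C)u\subset L^2\}.$$

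*Proof.* The first statement is Theorem B. By [BS, §5.3], $\mathcal S(\boldsymbol H)$ is the domain of a self-adjoint extension. ∎

**Remark.** The second order operators $\mathcal D^{2,-1}(C)$ of [BS] have content $1$. By Proposition 2.2.1 they are the images under $\Phi_{P\bar P}$ of the linear functions on $X_{\bar P}$. For odd $n$, the normalization of [BK2, H2] leads instead to operators of order three. So the normalization forced by Theorem A is not always the one given by the dual group.

## 5 The Fourier transforms

In this section we construct the operators of Theorem C by normalizing $R=R_{QP}$. The group $G$ is split over $F$.

### 5.1 A criterion

#### 5.1.1 Moderate families

A *strip* is a set of characters in one connected component whose real parts range over a bounded set. Restriction to a maximal compact subgroup identifies the spaces $I_P(\chi)$ along a component.

Call a meromorphic family *moderate* if on each strip it becomes holomorphic and polynomially bounded after multiplication by a nonzero polynomial. The bounds are taken in the $C^\infty$ topology. By Cauchy's estimates, the polynomial is not needed on a closed strip contained in an open strip where the family is holomorphic.

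For $z\in\mathcal O_Q^m$ and $\nu=m\nu_Q$ we have
$$z\,R(\chi)=R(\chi\nu)\,\Theta^{-1}(z).$$
On a given strip, the integral on the right converges and is bounded once $m$ is large. The functions $z$ have no common zero. Hence $R$ is moderate.

#### 5.1.2 Good normalizations

Let $\gamma$ be a moderate scalar function. We call $N=\gamma R$ *good* if the following hold.

* **(N1)** Conjugation by $N$ is an isomorphism $\Psi:\mathcal A_P\to\mathcal A_Q$.
* **(N2)** On each component, $N$ is holomorphic for $\operatorname{Re}\chi$ in a neighborhood of $-\mathcal C_Q$.
* **(N3)** $N(\chi)$ is unitary for unitary $\chi$.

By Theorem A, the restriction of $\Psi$ to $\mathcal D_P$ is one of the isomorphisms $\Phi_{QP}$.

**Proposition.** *A good $N$ defines an equivariant unitary operator $\mathcal F:\boldsymbol H_P\to\boldsymbol H_Q$. It maps $\mathcal S_P$ onto $\mathcal S_Q$ and satisfies $\mathcal FD=\Psi(D)\mathcal F$.*

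*Proof.* The Mellin transform along $T(F)$ decomposes $\boldsymbol H_P$ into a direct integral of the completed spaces $I_P(\chi)$, with $\chi$ unitary. Let $\mathcal F$ be the direct integral of the $N(\chi)$.

Let $f$ be smooth, compactly supported and $T_c$-finite. Its Mellin transform $f_\chi$ is entire and decreases rapidly in strips. By (N2), for any $\sigma\in-\mathcal C_Q$,
$$\mathcal Ff=\int_{\operatorname{Re}\chi=\sigma}N(\chi)f_\chi\,d\chi .$$
For $D$ of total degree $\mu$, choose $\sigma$ so that $\sigma$ and $\sigma+\mu$ both lie in $-\mathcal C_Q$. Differentiating under the integral sign gives $\Psi(D)\mathcal Ff=\mathcal FDf$. In particular $\mathcal Ff\in\mathcal S_Q$.

For $u\in\mathcal S_Q$, Theorem B now gives
$$\langle Df,\mathcal F^{-1}u\rangle=\langle\Psi(D)\mathcal Ff,u\rangle=\langle f,\mathcal F^{-1}\Psi(D)^*u\rangle .$$
Hence $\mathcal F^{-1}u\in\mathcal S_P$ and $D^*\mathcal F^{-1}u=\mathcal F^{-1}\Psi(D)^*u$. Taking for $u$ the dense set of vectors $\mathcal Ff$ shows that $\Psi$ preserves $*$.

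Thus $\mathcal F^{-1}\mathcal S_Q\subset\mathcal S_P$ is the domain of a self-adjoint action. A self-adjoint action has no proper symmetric extension, so the inclusion is an equality. ∎

### 5.2 Complex groups

#### 5.2.1 The gamma factor

By Lemma 6.1 in the appendix, $c_\mu(\lambda)$ is a constant multiple of $\boldsymbol\Gamma(\lambda+\mu)/\boldsymbol\Gamma(\lambda)$ for a finite product
$$\boldsymbol\Gamma(\lambda)=\prod_j\Gamma(a_j+\xi_j(\lambda))^{e_j},\qquad a_j>0,\quad e_j=\pm1. \tag{9}$$
Each $\xi_j:\Lambda\to\mathbb Z$ is surjective, nonnegative on $\mathcal C_P$, and nonpositive on $\mathcal C_Q$. In particular $\xi_j(\nu_Q)<0$.

Let $F=\mathbb C$. A character $\chi$ is a pair $(\lambda,\lambda')$ with $\kappa=\lambda-\lambda'\in\Lambda$, and $\operatorname{Re}\chi=\operatorname{Re}(\lambda+\lambda')$. Put
$$\gamma(\chi)=\prod_j\left(\frac{\Gamma(a_j+\xi_j(\lambda))}{\Gamma(1-a_j-\xi_j(\lambda'))}\right)^{e_j}.$$
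This function is moderate by Stirling's formula. By the reflection formula, exchanging $\lambda$ and $\lambda'$ multiplies it by $(-1)^{\sum_j\xi_j(\kappa)}$. So $N=\gamma R$ commutes with complex conjugation up to this sign.

#### 5.2.2 Verification of the criterion

**Proposition.** *A constant multiple of $N=\gamma R$ is good.*

*Proof.* On $\mathcal D_P$, conjugation by $N$ equals $\Phi_{QP}$ up to an element of $T$. Complex conjugation gives the corresponding statement for $\overline{\mathcal D_P}$. This proves (N1).

For $z\in\mathcal O^m_Q$ and $\nu=m\nu_Q$ we have
$$\bar z\,N(\chi)=\gamma(\chi\bar\nu)\,R(\chi\bar\nu)\,\Psi^{-1}(\bar z).$$
Fix a strip and take $m$ large. Then $R(\chi\bar\nu)$ is holomorphic, and the functions $\Gamma(1-a_j-\xi_j(\lambda'+\nu))$ have no zeros or poles. Hence $N/\boldsymbol\Gamma(\lambda)$ is entire. By symmetry, so is $N/\boldsymbol\Gamma(\lambda')$.

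It follows that the polar set of $N$ is a locally finite union of hyperplanes. On each of them, for some $j$, both $\xi_j(\lambda)$ and $\xi_j(\lambda')$ are negative constants. Since $\xi_j\ge0$ on $-\mathcal C_Q$, this proves (N2).

Consider the moderate scalar function
$$\theta(\chi)=N(\bar\chi^{-1})^*N(\chi).$$
By (N1) and its adjoint, conjugation by $\theta$ is an automorphism of $\mathcal A_P$. Apply it and its inverse to elements of content $1$ and to their complex conjugates. We find that $\theta(\chi\mu)/\theta(\chi)$ and $\theta(\chi\bar\mu)/\theta(\chi)$ are polynomials in $(\lambda,\lambda')$ with polynomial inverses. So they are constants.

The polar set of $\theta$ is therefore invariant under $\Lambda\times\Lambda$. On each polar hyperplane, $\xi_j(\lambda)$ and $\xi_j(\lambda')$ are real constants of the same sign. A suitable translation gives them opposite signs. Hence $\theta$ has no poles.

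On a fixed component, $\theta$ is an exponential times a $\Lambda$-periodic entire function of $\lambda$. Expand the latter in a Fourier series. Each resulting term of $\theta$ is an exponential that is polynomially bounded in strips, so its exponent is real. Thus there is only one term. Since $\theta\ge0$ on unitary characters, its exponent is zero.

So $\theta$ is a positive constant $\theta_\kappa$ on each component. The map $\kappa\mapsto\theta_\kappa/\theta_0$ is a homomorphism, and complex conjugation gives $\theta_{-\kappa}=\theta_\kappa$. Hence $\theta$ is constant, and rescaling $N$ gives (N3). ∎

### 5.3 The real cases

#### 5.3.1 The gamma factor

We now take $F=\mathbb R$, under the assumptions of Theorem C. By composing operators, we may assume that $\mathcal C_P$ and $\mathcal C_Q$ share a wall. The integral $R$ is then taken over the big cell of a Grassmannian of a subgroup $SL_{k+l}$, with $k\le l$. If $M$ is a torus, then $k=l=1$.

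The coroots of $U_P\cap U_{\bar Q}$ all define the same cocharacter $\xi$ of $T$. Write $\chi\circ\xi=\omega=|\cdot|^s\operatorname{sgn}^\epsilon$, with $\epsilon\in\{0,1\}$ and $s=\xi(\lambda)$. Put
$$L(\omega)=\pi^{-(s+\epsilon)/2}\,\Gamma\Big(\frac{s+\epsilon}2\Big),\qquad a_j=\frac{l-k}2+j,$$
$$\gamma(\chi)=\prod_{j=1}^k i^{\epsilon}\,\frac{L(\omega|\cdot|^{a_j})}{L(\omega^{-1}|\cdot|^{1-a_j})}.$$
Up to conventions, these are the factors of [BK2]. The function $\gamma$ is moderate. The ratio $c'_\mu=\gamma(\chi\mu)/\gamma(\chi)$ equals $1$ if $\xi(\mu)=0$. It equals $\prod_j\frac{i}{2\pi}(s+a_j)$ if $\xi(\mu)=1$.

#### 5.3.2 Verification of the criterion

**Proposition.** *A constant multiple of $N=\gamma R$ is good.*

*Proof.* **(N3).** Put $\gamma_0(\omega)=L(\omega|\cdot|)/L(\omega^{-1})$. Embed $I_P(\chi)$ in a principal series and use the product formula for intertwining operators. Up to a positive constant,
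$$\eta(\chi)^{-1}=\prod_r\gamma_0(\omega|\cdot|^r)\,\gamma_0(\omega^{-1}|\cdot|^{-r}).$$
Here $r$ runs over the $kl$ numbers $\langle\rho_M,\alpha^\vee\rangle$, for the roots $\alpha$ of $U_P\cap U_{\bar Q}$. These numbers form the strings $1-a_j,\,2-a_j,\dots,a_j-1$. Since $\gamma_0(\omega)\gamma_0(\omega^{-1}|\cdot|^{-1})=1$, the product telescopes. For unitary $\chi$ it equals $|\gamma(\chi)|^2$.

**(N2).** The value $Rf(g)$ is the integral over the Grassmannian of a translate of $f$ against $\omega^{-1}(\Delta)|\Delta|^{-(k+l)/2}$, where $\Delta$ is a Plücker coordinate. In each standard chart, $\Delta$ is, up to sign, a minor of size $r\le k$ of the coordinate matrix. By [GJ], the family of distributions
$$\omega'(\det x)\Big/\prod_{j=1}^rL(\omega'|\cdot|^j)$$
on real $r\times r$ matrices is entire in the character $\omega'$. Hence $N/\prod_jL(\omega|\cdot|^{a_j})$ is entire.

Thus $N$ is holomorphic for $\operatorname{Re}s>-1$, which proves (N2). By (N3), $N(\chi)^{-1}=N(\bar\chi^{-1})^*$ is holomorphic for $\operatorname{Re}s<1$.

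**(N1).** In degree $\mu$ we have $NDN^{-1}=\Phi_{QP}(D)p_\mu$, where $p_\mu=c'_\mu/c_\mu$ satisfies (5). The fundamental weights of $P$ generate $\Lambda$, and they satisfy $\xi(\mu)\in\{0,1\}$. It suffices to show that $p_\mu$ is constant for each of them.

Both $c'_\mu$ and $c_\mu$ are $P$-positive; for $c_\mu$ see Lemma 6.1. So each component of the divisor of $p_\mu$ is a hyperplane $\zeta(\lambda)=-a$, with $a>0$ and $\zeta\ge0$ on $\mathcal C_P$.

Let $x\in\mathcal O_{P,\mu}$ be real and nonzero. By (N3), the operator $NxN^{-1}$ is formally self-adjoint. Its content is proportional to $p_\mu$. So the divisor is invariant under $\lambda\mapsto-\lambda-\mu$. This forces $a<\zeta(\mu)$. Hence each component contains a point $-t\mu$ with $0<t<1$.

Near such a point, $N^{\pm1}$ is holomorphic at both $\chi$ and $\chi\mu$. So $NxN^{-1}$ is holomorphic and nonzero there, which is impossible along a zero or pole of its content. The divisor is therefore empty. ∎

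Propositions 5.1.2, 5.2.2 and 5.3.2 prove Theorem C, except for its last formula. That formula is proved in Section 6.2.

## 6 Appendix

### 6.1 The form of the cocycle

The second assertion below is an instance of the classical Ore–Sato description of hypergeometric terms. We include the proof because we need the signs.

**Lemma.** *For $\mu\in\Lambda_P$, the function $c_\mu$ is a $P$-positive polynomial. There is a function $\boldsymbol\Gamma$ as in* (9) *such that $c_\mu$ is proportional to $\boldsymbol\Gamma(\lambda+\mu)/\boldsymbol\Gamma(\lambda)$ for all $\mu\in\Lambda$.*

*Proof.* Let $\mu\in\Lambda_P$. The family $\iota^Qc_\mu=\Phi_{QP}(\iota^P)$ is polynomial and has content $1$. Assertion 2 of Proposition 2.2.1 shows that $c_\mu$ is a polynomial. Assertion 3 shows that it divides the product of those $\ell_\beta$ for which $\beta$ is a sum of roots of $U_Q$. The linear parts of these $\ell_\beta$ are rational, nonnegative on $\mathcal C_P$, and nonpositive on $\mathcal C_Q$. This proves the first assertion.

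Finitely many elements of $\Lambda_P$ generate $\Lambda$. By (5), each $c_\mu$ is therefore proportional to a product $\prod_\xi r^\xi_\mu(\xi(\lambda))$. Here $\xi$ runs over a fixed finite set of surjections $\Lambda\to\mathbb Z$ with the stated signs. Each $r^\xi_\mu$ is a monic rational function with real zeros and poles.

Fix $\xi$ and drop it from the notation. The functions $r_\mu$ satisfy (5). Choose $\mu_1$ with $\xi(\mu_1)=1$, and write $r_{\mu_1}(s)=\prod_j(s+a_j)^{e_j}$ in lowest terms.

If $\xi(\mu)=0$, the two expressions for $r_{\mu+\mu_1}$ show that $r_\mu$ is periodic. Hence $r_\mu=1$. It follows that, for every $\mu$,
$$r_\mu(s)=\prod_j\left(\frac{\Gamma(s+a_j+\xi(\mu))}{\Gamma(s+a_j)}\right)^{e_j}.$$
Finally, take $\mu\in\Lambda_P$ with $\xi(\mu)>0$. The zero or pole of $r_\mu$ at $-\min_ja_j$ is not cancelled. By the first assertion, $\min_ja_j>0$. ∎

### 6.2 The Schwartz space as a sum

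Identify all the spaces $\mathcal S_Q$ with $\mathcal S=\mathcal S_P$ by the Fourier transforms. This respects the topologies and the action of $T(F)$. We must show that $\bigoplus_Q\mathcal S_Q^\circ\to\mathcal S$ is onto.

A continuous linear map of Fréchet spaces is onto if preimages of equicontinuous sets under its transpose are equicontinuous [MV, Theorem 26.1]. We verify this condition.

#### 6.2.1 Weighted norms

Choose a Euclidean norm on $\mathfrak a$. In polar coordinates on $X_Q(F)$ put
$$\|u\|_{Q,k}=\sum_E\|e^{k|h|}Eu\|,$$
where $E$ runs over the monomials of degree at most $k$ in a basis of $\operatorname{Lie}G(F)$. These norms define the topology of $\mathcal S^\circ_Q$. Let $W_{Q,k}$ be the corresponding completion. By a cutoff argument, it contains every smooth $u$ of finite norm. We use three facts.

**(a)** Translation by $e^h$ has norm at most $e^{k|h|}$ on $W_{Q,k}$. Every continuous seminorm on $\mathcal S$ is dominated by a multiple of some $\|\cdot\|_{Q,k}$.

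Both statements are clear in polar coordinates.

**(b)** Given $k$, the operator $\check b_{Q,m}$ maps $\mathcal S$ continuously into $W_{Q,k}$ for all large $m$. For $F=\mathbb C$ the same holds for $\check b_{Q,m}(\lambda')$.

Indeed, $e^{k|h|}$ is bounded by a finite sum of functions $e^{\mu(h)}$ with $\mu\in\Lambda$. For large $m$, each $\mu+m\nu_Q$ lies in $\Lambda_Q$. Now use (3) and (6).

For the third fact, fix a character of $T_c$. On the vectors that transform by it, polynomials in $\lambda$ or $\lambda'$ act as polynomials in the variable $\sigma$ of $S(\mathfrak a_{\mathbb C})$. Here $\sigma=\lambda$ for $F=\mathbb R$, and $\sigma=\lambda+\lambda'$ for $F=\mathbb C$. Put
$$g_n=\check b_{Q,n}\quad(F=\mathbb R),\qquad g_n=\gcd\big(\check b_{Q,n}(\lambda),\check b_{Q,n}(\lambda')\big)\quad(F=\mathbb C).$$

**(c)** Given $k$, for large $n$ the operator $g_n$ maps these vectors of $\mathcal S$ into $W_{Q,k}$.

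Only the complex case needs proof. Apply (b) with $k+1$. The Mellin transforms of $E\check b_{Q,n}(\lambda)u$ and $E\check b_{Q,n}(\lambda')u$ are holomorphic for $|\operatorname{Re}\sigma|<k+1$, with $L^2$ bounds on vertical subspaces. The transform of $Eg_nu$ is thus a quotient of a holomorphic function by each of two coprime polynomials. So it is holomorphic in the same tube.

By Cauchy's estimates, division by a polynomial preserves the $L^2$ bounds in smaller tubes. The Paley–Wiener theorem gives (c).

#### 6.2.2 Equicontinuity

Fix $k$. Choose $m$, depending only on $k$, such that (b) holds for every $Q$ and
$$m\,\zeta(\nu_Q)>k|\zeta|\qquad\text{for every nonconstant factor }a+\zeta\text{ of every }b_Q .$$

Let $\tau$ be a continuous functional on $\mathcal S$ with $|\tau(u)|\le\|u\|_{Q,k}$ on each $\mathcal S^\circ_Q$. Let $\tau_Q$ be the extension of $\tau|_{\mathcal S_Q^\circ}$ to $W_{Q,k}$.

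By (a) and cutoff, there is $k'\ge k$, depending on $\tau$, such that $\tau=\tau_Q$ on $\mathcal S\cap W_{Q,k'}$. By (b) and (4), each $u\in\mathcal S$ is a sum of elements of these intersections. Therefore
$$\tau(e^hu)=O(e^{k|h|})\qquad\text{for every }u\in\mathcal S. \tag{10}$$

**Claim.** *We have $\tau=\tau_Q$ on $\check b_{Q,m}^{\,2}\,\mathcal S$.*

*Proof.* By continuity it suffices to consider $u\in\mathcal S$ that transforms by a character of $T_c$. Put
$$\psi(h)=(\tau-\tau_Q)(e^h\check b_{Q,m}u).$$
By (a), (b) and (10), $\psi$ and all its derivatives are $O(e^{k|h|})$. By (c), applied with $k'$, we have $g_n(\partial)\psi=0$ for some $n\ge m$.

Write $g_n=g'g''$, where $g'$ divides $\check b_{Q,m}$ and $g''$ is a product of factors
$$a+j\zeta(\nu_Q)-\zeta(\lambda),\qquad j\ge m .$$
On the zero set of such a factor, $\zeta(\sigma)$ is a constant $c>m\zeta(\nu_Q)$. For $F=\mathbb R$ this is clear. For $F=\mathbb C$ the factor also divides $\check b_{Q,n}(\lambda')$, so $\zeta(\lambda')>0$ on its zero set, and the inequality follows.

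Thus $c>k|\zeta|$. The operator $\partial_\zeta-c$ is then injective on functions of growth $O(e^{k|h|})$. Removing the factors of $g''$ one at a time gives $g'(\partial)\psi=0$. Hence $\check b_{Q,m}$ annihilates $\psi$. Evaluating at $h=0$ proves the claim. ∎

The polynomials $\check b_{Q,m}^{\,2}$ have no common zero, so $1=\sum_Q\check b_{Q,m}^{\,2}\,q_Q$ for some $q_Q\in Z$. By the claim,
$$|\tau(u)|\le\sum_Q\big\|\check b_{Q,m}^{\,2}\,q_Qu\big\|_{Q,k}.$$
The right-hand side is a continuous seminorm on $\mathcal S$ that does not depend on $\tau$. This proves equicontinuity and completes the proof of Theorem C. ∎
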